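# Noncrossing partitions: lattices of intermediate subfactors which do not come from finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the lattice $NC(n)$ of noncrossing partitions is, for every $n$, the lattice of intermediate subfactors of an irreducible finite depth inclusion of hyperfinite $\mathrm{II}_1$ factors. We then prove that, for $n$ large enough, it is not an interval in the subgroup lattice of any finite group. Subfactors therefore realize strictly more lattices than finite groups, as anticipated by F. Xu. It also follows that $NC(n)$, for large $n$, is not the congruence lattice of any finite algebra. The negative results use the classification of finite simple groups.

**Résumé.** Le treillis $NC(n)$ des partitions non croisées est, pour tout $n$, le treillis des facteurs intermédiaires d'une inclusion irréductible de profondeur finie. Pour $n$ assez grand, ce n'est ni un intervalle de sous-groupes d'un groupe fini, ni le treillis des congruences d'une algèbre finie.

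## 1. Introduction

When a finite group $G$ acts outerly on the hyperfinite factor $R$, each subgroup $H$ gives an irreducible inclusion $R\rtimes H\subset R\rtimes G$. Its lattice of intermediate subfactors is the interval $[H,G]$ of the subgroup lattice. Kac algebras and quantum groupoids extend this Galois correspondence to all inclusions of finite depth [NV].

In [W], Y. Watatani shows that an irreducible inclusion of finite index has a finite lattice, and asks which lattices occur. His examples, and those of M. Aschbacher [A2], cover all lattices with at most six elements. M.-C. David and N. M. Thiéry [DT] look for richer examples among Kac algebras. A basic question lies behind these studies: *do subfactors produce any lattice which finite groups do not?*

F. Xu [X2] realizes the lattices of height two with an even number of atoms. He observes that they would answer the question if the conjectures of Baddeley and Lucchini [BL] were true. To our knowledge, none of these lattices has been proved not to be an interval. The first finite lattice which is not an interval appears in a preprint of OpenAI [O] of September 2026. It is built for the needs of the proof, and we know of no subfactor which realizes it. The subfactor lattices computed recently in [HMS] are all intervals.

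We answer the question positively. **The lattice $NC(n)$ is the lattice of an irreducible finite depth inclusion for every $n$ (Theorem 3.1), and for all large $n$ it is not an interval in any finite group (Theorem 6.1).** For those $n$ it is not even the congruence lattice of a finite algebra (Corollary 6.6). Thus a classical family of lattices already refutes the finite lattice representation problem.

The inclusion is the multi-interval Jones–Wassermann subfactor [X1, LX] of the Fibonacci category. Two crossing chords can be drawn over or under each other, and this is why only noncrossing partitions survive.

For groups, we follow the general plan of [O], which builds on the reductions of [BL, A2, P]. One first bounds the almost simple case, using Ramsey's theorem and the classification of maximal subgroups. One then glues homomorphisms, and our arguments in 4.4 and 6.4 are versions of the gluing argument of [O]. We use no result of that preprint. Its lattice contains auxiliary branches which rule out normal subgroups and provide short maximal chains, and $NC(n)$ has nothing of the kind. We rely instead on the many copies of $NC(k)$ inside $NC(n)$, and on the symmetry between two disjoint chords.

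The bound on $n$ is not explicit. We do not decide whether every finite lattice comes from a subfactor.

In Section 2, we recall what we need about $NC(n)$. In Section 3, we construct the inclusion and compute its lattice. In Section 4, we give general results on a group which would realize $NC(n)$. In Section 5, we treat almost simple groups. Finally, in Section 6, we reduce the general case to that one.

## 2. The lattice $NC(n)$

### 2.1. Notations

Let $1,\dots,n$ be the vertices of a convex polygon. A partition of the vertices is *noncrossing* if its blocks have disjoint convex hulls. Under refinement, these partitions form a lattice $NC(n)$. It is graded of rank $n-1$, complemented and self-dual [K]. Each element is a join of atoms and a meet of coatoms.

We write $\langle B\rangle$ for the partition with one block $B$ and singletons elsewhere. The atoms are the chords $(ij)$. Among them are the $n$ *sides* of the polygon, which we order starting from a base vertex.

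### 2.2. Restrictions and contractions

The interval $[0,x]$ is the product of the $NC(|B|)$ over the blocks $B$ of $x$. We call $[0,\langle B\rangle]$ the *restriction* to $B$.

Removing $k$ sides cuts the boundary into $k$ arcs, which form a partition $z$. The interval $[z,1]\cong NC(k)$ is the *contraction* to those $k$ sides. Taking $k=2$ gives the coatoms $c_{gh}$, indexed by the pairs of sides. We use two configurations.

- Three coatoms $c_{gh},c_{hl},c_{gl}$ form a *triangle*. Any two of them have the same meet, and the three are the only elements strictly between this meet and $1$. That interval is not distributive.
- If $g_1<h_1<g_2<h_2<\cdots$, the coatoms $c_{g_ih_i}$ are *apart*. The interval above their meet is Boolean, with exactly these coatoms.

### 2.3. Homogeneity

In Sections 4 to 6, we argue by contradiction on a sequence of examples with $n\to\infty$, and we pass freely to subsequences. A quantity is *large* if it tends to infinity.

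Suppose the tuples of at most four sides are coloured with finitely many colours. By Ramsey's theorem, there is a large contraction in which the colour of a tuple depends only on the relative order of its sides. We refer to this as *homogeneity*.

## 3. The multi-interval inclusion of the Fibonacci category

### 3.1. The inclusion $\mathcal N\subset\mathcal M$

Let $\mathcal F$ be the unitary braided Fibonacci category. Its simple objects are $1$ and $\tau$, with $\tau\otimes\tau=1\oplus\tau$. The square of the braiding of $\tau\otimes\tau$ is not a scalar. Set $\delta=\dim\tau=(1+\sqrt5)/2$ and $\mu=1+\delta^2$.

Let $\mathcal C=\mathcal F^{\boxtimes n}$. Its simple objects are the $\tau_S$, which have $\tau$ at the vertices of $S$ and $1$ elsewhere. The braiding makes
$$\Phi:\mathcal C\to\mathcal F,\qquad x_1\boxtimes\cdots\boxtimes x_n\mapsto x_1\otimes\cdots\otimes x_n,$$
a unitary tensor functor, so that $\mathcal F$ is a unitary $\mathcal C$-module category. Let $A$ be the internal endomorphism algebra of $1\in\mathcal F$. It is a connected Q-system, and
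$$\operatorname{Hom}(Z,A)=\operatorname{Hom}(\Phi(Z),1).$$
The product $v*w$ of two such morphisms is obtained by drawing $v$ in front of $w$.

We realize $\mathcal C$ by bimodules over $\mathcal N=R$ [HY]. By [Lo], $A$ defines an irreducible inclusion $\mathcal N\subset\mathcal M$ of hyperfinite $\mathrm{II}_1$ factors. It has finite depth because $\mathcal C$ is a fusion category.

**Theorem 3.1.** *The inclusion $\mathcal N\subset\mathcal M$ has index $\big(\frac{5+\sqrt5}{2}\big)^{n-1}$, and its lattice $\mathrm l(\mathcal N\subset\mathcal M)$ of intermediate subfactors is isomorphic to $NC(n)$.*

### 3.2. Technical lemma

For a nonempty set $B$ of vertices, the sub-bimodules $\tau_S$ with $S\subset B$ span an intermediate subfactor $\mathcal M_B$. Its index over $\mathcal N$ is the coefficient of $1$ in $(1+\delta\tau)^{|B|}$. Since $(1+\delta\tau)^2=\mu(1+\delta\tau)$,
$$[\mathcal M_B:\mathcal N]=\mu^{|B|-1}.$$

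**Lemma 3.2.** *Let $\mathcal P$ be an intermediate subfactor containing no $\tau_S$ with $\emptyset\ne S\subset B$. Then the bimodule $\mathcal P\mathcal M_B$ has dimension $[\mathcal P:\mathcal N]\,\mu^{|B|-1}$.*

*Proof.* The bimodules $\mathcal P\ominus\mathcal N$ and $\mathcal M_B$ are disjoint, hence orthogonal. For $p,p'\in\mathcal P$ and $a,a'\in\mathcal M_B$, this gives
$$tr(a'^*p'^*pa)=tr\big(a'^*E_{\mathcal N}(p'^*p)\,a\big).$$
So multiplication is isometric on $\mathcal P\otimes_{\mathcal N}\mathcal M_B$. ∎

### 3.3. Proof of Theorem 3.1

For any partition $\pi$ with blocks $B_1,\dots,B_k$, set $\mathcal M_\pi=\mathcal M_{B_1}\cdots\mathcal M_{B_k}$. For morphisms with disjoint supports, $v_1*\cdots*v_k$ is $v_1\otimes\cdots\otimes v_k$ composed with a braid. Hence the bimodule $\mathcal M_\pi$ is the tensor product of the $\mathcal M_{B_i}$. It has dimension $\mu^{n-k}$, and it contains $\tau_{\{i,j\}}$ exactly when $i$ and $j$ lie in the same block.

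If the supports of $v$ and $w$ are disjoint and do not cross, one diagram slides into a gap of the other, and $v*w=w*v$. So $\mathcal M_\pi$ is an intermediate subfactor when $\pi$ is noncrossing. We get an order embedding of $NC(n)$ into $\mathrm l(\mathcal N\subset\mathcal M)$.

Conversely, let $\mathcal P$ be an intermediate subfactor. Link $i$ and $j$ when $\mathcal P$ contains $\tau_{\{i,j\}}$, that is, when $\mathcal P\supset\mathcal M_{\{i,j\}}$. Let $\pi$ be the partition into connected components. By Lemma 3.2, $\mathcal M_{\{i,j\}}\mathcal M_B=\mathcal M_{B\cup\{j\}}$ for $i\in B$ and $j\notin B$. Therefore $\mathcal P\supset\mathcal M_\pi$.

Let $S$ be a minimal nonempty set such that $\mathcal P$ contains $\tau_S$. Then $|S|\geq2$, since $\operatorname{Hom}(\tau,1)=0$. Apply Lemma 3.2 to $\mathcal P\cap\mathcal M_S$ and to $S$ minus one vertex. We get
$$1+\delta^{|S|}\le[\mathcal P\cap\mathcal M_S:\mathcal N]\le\mu=1+\delta^2,$$
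so $|S|=2$. Lemma 3.2 therefore applies to $\mathcal P$ and to a set $B$ of representatives of the $k$ blocks of $\pi$. It gives $[\mathcal P:\mathcal N]\le\mu^{n-k}$, so $\mathcal P=\mathcal M_\pi$.

Suppose finally that $a<b<c<e$, with $a,c$ in one block and $b,e$ in another. Then $\tau_{\{a,b,c,e\}}$ has multiplicity one in $\mathcal M_\pi$. But $\mathcal P$ contains the products of the caps $(ac)$ and $(be)$ in both orders. These are the over-crossing and the under-crossing, which are linearly independent. So $\pi$ is noncrossing. ∎

*Remark.* By [NV], $NC(n)$ is therefore an interval in the lattice of coideal subalgebras of a finite $C^*$-quantum groupoid.

## 4. Group models of $NC(n)$

A *model of size $n$* is a pair of finite groups $(G,H)$ with an isomorphism $x\mapsto K_x$ from $NC(n)$ to $[H,G]$. Restrictions and contractions of models are models. We may always factor out the core of $H$. We write $G^\infty$ for the last term of the derived series.

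### 4.1. Normal subgroups

**Lemma 4.1.** *Let $(G,H)$ be a model of size $n\ge4$, let $N$ be normal in $G$, and write $HN=K_m$.*

1. *If $m\ne0,1$, then $m=\langle I\rangle$ for an arc $I$ of two or three vertices. Moreover $H\cap N$ is normal in $G$, and so is $K_e\cap N$ for each side $e$ inside $I$.*
2. *If $N$ is solvable, then $N\le H$.*

*Proof.* (1) Suppose first that $n=4$. Then $m\neq(13)$. Otherwise every overgroup $K$ of $HN$ would equal $N(K\cap K_{(24)})$, which leaves two possibilities instead of four. Also $m\ne(12)(34)$. Otherwise the complements $(23)<(23)(14)$ of $m$ would give the same subgroup, by Dedekind's law. By restriction, for any $n$, the blocks of $m$ are arcs and only one of them, $I$, is not a singleton.

Let $J$ be the complement of $I$, and set $S_i=K_{\langle J\cup\{i\}\rangle}$ for $i\in I$. These subgroups generate $G$. Write $N_x=K_x\cap N$. Since $S_i\cap N=H\cap N$, this subgroup is normal in $G$, and we factor it out. For a side $e$ inside $I$, we have $\langle S_i,K_e\rangle\cap N=N_e$ for all $i$. So $N_e$ is normal as well.

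Suppose $I$ contains four consecutive vertices $1,2,3,4$. In $N_{(12)}\times N_{(23)}$, the subgroup $N_{(13)}$ is a complement of both factors. So it is the graph of an $H$-isomorphism. Likewise $N_{(23)}\cong N_{(34)}$. The graph of the resulting isomorphism $N_{(12)}\cong N_{(34)}$ gives a third atom below $(12)(34)$, which is absurd.

(2) Otherwise, we may assume that $H$ is core-free and that $N\ne1$ is abelian. Since $NC(n)$ is not modular, $m\ne1$. By (1), some $N_e$ is normal in $G$ and meets $H$ trivially. It is a minimal $H$-invariant subgroup, hence an elementary abelian $p$-group.

Restrict to three vertices containing $e$, and then to four. The side $e$ has respectively two and three complements. These correspond to the complements of $N_e$ containing $H$, which are parametrized by a group of $N_e$-valued cocycles. So $2$ and $3$ are both powers of $p$, a contradiction. ∎

A model is *reduced* if every normal subgroup $N$ satisfies $N\le H$ or $HN=G$. For $n\ge6$, the lemma shows that there is a largest $m\neq1$ coming from a normal subgroup. Contracting its (at most two) sides gives the *reduced contraction*. It follows from (2) that $G=HG^\infty$.

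### 4.2. The socle of a reduced model

Let $(G,H)$ be a large reduced model with $H$ core-free, and let $N$ be a minimal normal subgroup. The map $x\mapsto N_x=K_x\cap N$ identifies $NC(n)$ with the lattice of $H$-invariant subgroups of $N$ containing $H\cap N$.

By Lemma 4.1, $N$ is not abelian. Its centralizer is trivial, since otherwise it would supplement $H$ and every $N_x$ would be normal in $G$. So $N=T^X$ is the socle of $G$, where $T$ is simple and $H$ is transitive on $X$.

We identify $T$ with one factor. Let $H_1$ be its normalizer in $H$, let $\varphi:H_1\to\operatorname{Aut}T$ be the action, and let $\pi(x)\le T$ be the projection of $N_x$. For an $H_1$-invariant $U\le T$, we write $U^X$ for the product of its $H$-conjugates. We call $x$ a *product* if $N_x=\pi(x)^X\neq1$, and *subdirect* if $\pi(x)=T$.

We recall the standard description of subdirect subgroups (see [P]). An $H$-invariant subdirect subgroup of $N$ is a product of diagonal copies of $T$, one on each block of an $H$-invariant partition of $X$. If it is proper, it meets the factor $T$ trivially. The stabilizer $S\le H$ of the block containing this factor acts on the corresponding diagonal, which we identify with $T$ by projection. This gives an extension $\psi:S\to\operatorname{Aut}T$ of $\varphi$. We obtain an order-reversing bijection between the $H$-invariant subdirect subgroups and the extensions $(S,\psi)$ of $\varphi$ to subgroups of $H$.

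### 4.3. Product type and diagonal type

The model has *product type* if all its coatoms are products, and *diagonal type* if $0$ is subdirect. A model is *almost simple* if $G$ is almost simple and its socle supplements $H$.

**Lemma 4.3.** *In the setting of 4.2:*

1. *Each coatom is a product or is subdirect. If $1\ne\pi(x)\ne T$, then $\pi(x)^X$ defines an element $y$ with $x\le y<1$, and all coatoms above $y$ are products.*
2. *The relation "$g=h$ or $c_{gh}$ is a product" is an equivalence relation on the sides. Hence some large contraction has product type or diagonal type.*
3. *In product type, $T$ is the socle of an almost simple model of size at least $n-2$.*
4. *In diagonal type, let $(S,\psi)$ correspond to $H\cap N$. Then $(S,H_1)$ is a model of size $n$, which we call the* dual model. *In particular $X$ has a chain of $n$ invariant partitions.*

*Proof.* (1) The subgroup $\pi(x)^X$ is $H$-invariant and contains $N_x$. When it is nontrivial, it lies in no proper subdirect subgroup.

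(2) If two coatoms of a triangle are products, so is their meet. By (1), so is the third coatom. Now either one class is large, or there are many classes. In the second case, take a proper contraction to pairwise inequivalent sides. Its bottom is subdirect by (1).

(3) Every $N_x$ equals $\pi(x)^X$, as an intersection of products. So $(H_1T,H_1)$ is a model of size $n$. Its reduced contraction, modulo the core, is almost simple with socle $T$.

(4) By 4.2 the lattice is anti-isomorphic to $[H_1,S]$, and $NC(n)$ is self-dual. ∎

### 4.4. Technical lemma

**Lemma 4.4.** *Let $P$, $P_j$ and $P_{jl}=P_{lj}$ be subgroups of a group, each a direct power of the same nonabelian simple group. Assume that all the inclusions $P\le P_j\le P_{jl}$ are subdirect. Then the group generated by the $P_j$ is a product of pairwise commuting subgroups $Q_A\ge A$, indexed by the simple factors $A$ of $P$. An element normalizing $P$ and every $P_j$ permutes the $Q_A$ as it permutes the $A$.*

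*Proof.* Each simple factor of $P_j$ or of $P_{jl}$ receives a nontrivial projection from exactly one $A$. Say that it lies over $A$. Let $Q_A$ be generated by the simple factors of the various $P_j$ which lie over $A$. If $A\neq A'$, a factor of $P_j$ over $A$ and a factor of $P_l$ over $A'$ have disjoint supports in $P_{jl}$, so they commute. ∎

## 5. Almost simple models

In this section we prove the following theorem, family by family.

**Theorem 5.** *The sizes of the almost simple models are bounded.*

### 5.1. Members and carriers

Suppose that $(G,H_0)$ is a large almost simple model, with socle $T$. When $T$ is classical, we first arrange by homogeneity that all coatoms have the same class, in the sense of 5.4. We then contract to a large number $k$ of sides which cut the polygon into large arcs. Let $H$ be the new bottom. We call the subgroups in $[H,G]$ *members*, and we use homogeneity on these $k$ sides whenever needed.

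Let $K=K_x$ be a member. As a partition of the original polygon, $x$ has only large blocks. For a block $B$, let $x_B$ be obtained from $x$ by breaking $B$ into singletons. Then $(K,K_{x_B})$ is a model of size $|B|$. Let $C$ be the core of the bottom of its reduced contraction. The socle of $K/C$ is a nonabelian chief factor of $K$, which we call the *carrier* of $B$. A normal subgroup of $K$ *covers* it if it is not contained in $C$.

A coatom has two blocks. The one containing the base vertex is its *outer* block.

**Lemma 5.1.** *Let $K$ be a member.*

1. *The solvable normal subgroups of $K$ lie in $H_0$.*
2. *A normal subgroup $N$ of $K$ satisfies $K=H_0N$ if and only if it covers all carriers. Such subgroups are stable under intersections and commutators, and they satisfy $N_G(N)=K$.*
3. *Let $L^X$ be a carrier. If the chains of $K$-invariant partitions of $X$ have bounded length, then $L$ is the socle of a large almost simple model.*

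*Let $M,M'$ be two coatoms which are apart, and set $D=M\cap M'$. Up to homogeneity, the following hold for $M$, and likewise for $M'$.*

4. *$D$ contains each normal subgroup of $M$ which does not cover the outer carrier.*
5. *Suppose that (3) applies to the outer carrier $L^X$. Then $D$ meets it in a product $R^X$, and $D$ induces on $L$ a maximal subgroup $\bar D$ of the almost simple group induced by $M$. If $L$ is classical, the class of $\bar D$ is the common class of the coatoms of some large almost simple model.*

*Proof.* For (1) and the first claim of (2), apply Lemma 4.1 to each block. Stability holds because carriers are perfect. Write $N_G(N)=K_y$. On each block of $y$, the normal subgroup $N$ defines an element of large rank, which is the top by Lemma 4.1. So $y=x$. Claim (3) follows from Lemma 4.3.

The subgroup $D$ is a coatom in the models of both outer blocks. Passing to a reduced contraction removes at most two sides. By homogeneity, these are not among the sides defining the other coatom, which gives (4).

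For (5), take for $M$ the coatom defined by the first two sides. The subgroups $D$ are then the coatoms of a large homogeneous contraction of its outer model. This contraction has product type, and Lemma 4.3 (3) applies. For $M'$, use the last two sides. Homogeneity extends the conclusion to all pairs. ∎

We keep the notation $M,M',D$ for the rest of the section. By 2.2, **every proper overgroup of $D$ lies in $M$ or in $M'$.**

### 5.2. Groups of bounded rank

The order of $T$ is clearly large. Suppose that $T$ is of Lie type, with ambient adjoint group $\mathbf G$ of bounded dimension. We argue by induction on that dimension. By Larsen and Pink [LP, Theorems 0.2 and 0.5], each subgroup of $T$ is of one of two kinds.

- It has boundedly many nonabelian composition factors. Each has bounded order, or is of Lie type for an algebraic group of smaller dimension.
- It lies between $(\mathbf G^\sigma)'$ and $\mathbf G^\sigma$ for some Frobenius map $\sigma$.

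By Lemma 5.1 (3) and induction, every member meets $T$ in a subgroup of the second kind. Let $\sigma$ correspond to $H$. The Frobenius maps which fix $(\mathbf G^\sigma)'$ pointwise are the powers of $\sigma$. So $[H,G]$ is the lattice of divisors of an integer, and it cannot contain a triangle.

### 5.3. Alternating groups

We use [LMPS, Theorem 1.1]. In a Boolean interval of rank at least $4$ whose top is an alternating or symmetric group, all coatoms but at most two are the stabilizers of a chain of regular partitions, or of a chain of regular product structures. Such a stabilizer has a *base group*, the kernel of its action on the parts or coordinates.

Apply this to four coatoms which are apart. We find $M$ and $M'$ such that the structure of $M$ refines that of $M'$. Then $D$ contains the base group of $M$, but not that of $M'$. So the base group of $M$ does not cover its outer carrier. By Lemma 5.1 (4), that of $M'$ does. This contradicts homogeneity.

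### 5.4. Classical groups: notations

From now on $T$ is classical. Its natural module $V$ has large dimension $d$ over a field $F$ of characteristic $p$, and $q=|F|$. The group $G$ acts on $\operatorname{End}V$ by semilinear automorphisms or anti-automorphisms. Subalgebras are understood to contain $F$, and to be stable under the adjoint when $V$ has a form.

When $T$ is linear and $G$ contains a duality, a "subspace" means a pair of subspaces of $V$ and $V^*$, and the pairing plays the role of the form. We write $\Omega(U)$ for the quasisimple classical group of a nondegenerate subspace $U$.

By Aschbacher's theorem [A1, KL], a subgroup of $G$ not containing $T$ lies in a geometric subgroup or belongs to the family $\mathcal S$. Groups in $\mathcal S$ are almost simple. Their socle is absolutely irreducible, is not defined over a proper subfield, and preserves no additional form. The *class* of a maximal subgroup is the first of the following descriptions which it fits.

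- **(a)** The normalizer of a parabolic subgroup.
- **(b)** The stabilizer of a nondegenerate subspace, or of a nonsingular line when $p=2$.
- **(c)** The normalizer of an $r$-group of symplectic type.
- **(d)** The normalizer of a subalgebra $\mathbb B$ which is *split* (spanned by the projections of a direct decomposition), a *field* of prime degree, or *central simple*. These count as three classes.
- **(e)** The stabilizer of a decomposition $V_1\otimes\cdots\otimes V_t$, whose factors it permutes primitively.
- **(f)** The stabilizer of a subfield structure or of an additional form.
- **(g)** A group in $\mathcal S$.

The stabilizers of such structures satisfy the hypothesis of Lemma 5.1 (3), whether or not they are maximal. Indeed their isomorphic summands or tensor factors fall into at most two types, and the alternating group of each type is induced. By 5.2 and 5.3:

> $(\ast)$ If a member is such a stabilizer, or is almost simple, its carriers are powers of classical groups of large dimension.

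We exclude the classes in order. By Lemma 5.1 (5), $\bar D$ never belongs to a class which has already been excluded.

### 5.5. The classes (a), (b) and (c)

**Class (a).** Let $P,P'$ be the intersections with $T$ of two coatoms of a triangle. By Lemma 5.1 (1), $O_p(P)\le H_0$, so $O_p(P)\le P'$. Hence $P\cap P'=(P\cap P')O_p(P)$ is parabolic. The overgroups of a parabolic subgroup form a Boolean lattice, a contradiction.

**Class (b).** Let $M$ stabilize $U$, chosen so that the outer carrier acts on $U^\perp$. Define $U'$ likewise for $M'$.

Suppose $\dim U\ge7$. By Lemma 5.1 (4), $D$ contains $\Omega(U)$ and $\Omega(U')$. Both stabilize $U\cap U'$, which is therefore zero. Then $[U',\Omega(U)]\subset U\cap U'=0$, so $U'$ is orthogonal to $U$. Since $M\ne M'$, we have $U+U'\ne V$. The stabilizer of $U+U'$ is a proper overgroup of $D$ lying in neither $M$ nor $M'$, a contradiction.

Suppose $\dim U<7$. By $(\ast)$, the elements of $T$ which act on $U$ by scalars cover both carriers of $M$. Take twenty coatoms $M_i$ which are apart, with subspaces $U_i$. By Lemma 5.1 (2), $M_1\cap\dots\cap M_j$ is generated by $H_0$ and by elements acting by scalars on $U_1+\dots+U_j$. Since it is not contained in $M_{j+1}$, this sum does not contain $U_{j+1}$. So $W=\sum U_i$ has bounded dimension, at least $20$.

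The stabilizer of $W$ lies in some $M_i$. By Witt's theorem it induces all the isometries of $W$, so these stabilize $U_i$. Let $W_0$ be the singular radical of $W$. The maps $w\mapsto w+f(w)$, with $f:W/W_0\to W_0$ linear, are isometries, and $U_i\cap W_0=0$. Hence $W_0=0$.

The isometry group of $W$ is then irreducible, except when $p=2$ and $W\cap W^\perp$ is a nonsingular line. In that case $U_i$ is this line, and it is orthogonal to the other $U_j$. By homogeneity, the $U_j$ are pairwise orthogonal lines. So $W\subset W^\perp$, a contradiction.

**Class (c).** The groups $Z=O_r(M\cap T)$ and $Z'=O_r(M'\cap T)$ are distinct, elementary abelian of the same order, and self-centralizing in $T$. By Lemma 5.1 (1), both are normal in $D$. So $C_Z(Z')$ is a proper nonzero $D$-invariant subspace of $Z$. But $Z$ is the natural module of the carrier of $M$. Hence $\bar D$ has class (a) or (b), which are excluded.

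### 5.6. The class (d)

Write $M=N_G(\mathbb B_M)$. In the central simple case we have $V=U\otimes W$, and we take $\mathbb B_M=\operatorname{End}U$, with the outer carrier acting on $W$.

Suppose $\dim U\ge5$. The simple classical groups of $U$ and $U'$ are normal in $D$ and distinct, so they commute. Then $\mathbb B_M\mathbb B_{M'}=\operatorname{End}(U\otimes U')$, and this subalgebra is proper since $M\neq M'$. Its normalizer contains $D$ and a classical group on $U\otimes U'$. So it lies in neither $M$ nor $M'$, a contradiction.

In all the remaining cases, the group induced by $M$ on $\mathbb B_M$ has no classical composition factor of large dimension. By $(\ast)$, $C_T(\mathbb B_M)$ covers both carriers. Consider any family of coatoms, with intersection $K$, whose algebras generate $\mathbb E$. Lemma 5.1 (2) gives
$$K=H_0\,C_T(\mathbb E)=N_G(\mathbb E).\tag{1}$$
In particular, $\mathbb E$ grows strictly whenever $K$ shrinks.

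*Step 1: $H$ is irreducible.* Otherwise some coatom $M$ contains the stabilizer of an $H$-invariant subspace which is totally singular, nondegenerate, or a nonsingular line. The first case is impossible because $M$ is not parabolic. So $M$ contains $\Omega(V_1)$ for a nondegenerate $V_1$ of dimension at least $d/2$, which is $H$-invariant in case of equality.

The group $\Omega(V_1)$ has no nontrivial action on $d$ points, and no nontrivial projective representation of degree at most $4$. So it centralizes $\mathbb B_M$, which must act on $V_1$ by scalars. Hence $\mathbb B_M$ is split, with two summands, one of which is $V_1$. By (1), $M$ then stabilizes $V_1$, a contradiction.

It follows that all $H$-invariant subalgebras are semisimple.

*Step 2: if $\mathbb A\ne F$ is a commutative $H$-invariant subalgebra and $C_T(\mathbb A)\le M$, then $\mathbb B_M\subset\mathbb A$.* Apply $(\ast)$ to $N_G(\mathbb A)$. It shows that $C_T(\mathbb A)^\infty$ is a product of classical groups of large dimension, so its commutant is $\mathbb A$. This group is normalized by $H$, which induces on $\mathbb B_M$ the same group as $M$. Its image in that group is therefore normal, hence trivial.

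*Step 3: some $\mathbb B_M$ commutes with all the others and is commutative.* Let $\mathbb E$ be generated by all the $\mathbb B_M$. By (1), its dimension is large and its normalizer is $H$.

Suppose its centre is $F$. Then $\mathbb E=\operatorname{End}U$ for a tensor factor $U$ of large dimension. (When $p=2$, the irreducibility of $H$ forces the forms to be the standard ones for this decomposition.) The classical group of $U$ is normal in $H$. As in Step 2, it centralizes every $\mathbb B_M$, hence $\mathbb E$, which is absurd.

So the centre $\mathbb A$ is larger than $F$. The proper subgroup $HC_T(\mathbb A)$ lies in some coatom $M$, and $\mathbb B_M\subset\mathbb A$ by Step 2. This already excludes the central simple case.

*Step 4: conclusion.* Put this coatom in a triangle $M_1,M_2,M_3$, as $M_1$. The algebra $\mathbb B_{M_1}\mathbb B_{M_2}$ is commutative, and it contains $\mathbb B_{M_3}$ by Step 2.

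In the field case, this algebra has no nontrivial idempotent. Otherwise, by Step 2, the span of its idempotents would contain one of the fields $\mathbb B_M$. So it is a finite field generated by two extensions of prime degree, and it cannot contain a third.

In the split case, homogeneity shows that the algebras of any triangle commute. Consider the $k-1$ coatoms which involve the first side. Their intersection is $H$, and their algebras generate a split algebra $\mathbb A$, whose summands we call cells. The group $H$ is transitive on the cells. Adding the algebras one at a time, in any order, we see from (1) that each summand of each of them consists of at least $2^{k-2}$ cells.

Now $T$ contains an element which permutes cyclically three isometric cells, or three dual pairs of cells, and fixes the others. It lies in $N_G(\mathbb A)=H$. It fixes a cell in every summand of these $k-1$ algebras, so it centralizes them all. Hence it centralizes $\mathbb A$, which is absurd.

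### 5.7. The class (e)

By $(\ast)$, the $V_i$ have large dimension and both carriers of $M$ are its socle $L^t$. So $D$ permutes the $V_i$ primitively, as $M$ does. By Lemma 5.1 (5), $D\cap L^t=R^t$, and $\bar D$ has class (e) with large factors, (f) or (g). In each case the socle of $R$ is absolutely irreducible on $V_1$. It is a product of nonabelian simple groups, permuted transitively by $\bar D$.

So $E=\operatorname{soc}(R)^t$ is absolutely irreducible on $V$ and has trivial centralizer in $T$. It is therefore the socle of $D\cap T$, and $M'$ gives the same group. The simple factors of $E$ define a tensor decomposition which refines those of $M$ and $M'$, and $D$ is transitive on its factors.

The stabilizer of this decomposition lies in $M$, say. It induces at least the alternating group on the factors, so it preserves no proper coarsening. Hence this decomposition is that of $M$. By primitivity it is also that of $M'$, a contradiction.

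### 5.8. The class (f)

Suppose first that $T$ is symplectic, $p=2$, and that $M,M'$ stabilize quadratic forms. The sum of these forms is the square of a linear form. So $D$ lies in a parabolic subgroup, which is impossible.

In all other cases, $M^\infty=C_T(\alpha_M)^\infty$ and $M=N_G(M^\infty)$, where $\alpha_M\in\operatorname{Aut}T$ has prime order and is not induced by a linear map.

We claim that $H^\infty$ is absolutely irreducible. Otherwise, by Clifford theory, $H$ stabilizes a subspace or normalizes a proper subalgebra, larger than $F$, which is commutative semisimple or central simple. The corresponding stabilizer lies in a coatom $M$, so it is not parabolic. By $(\ast)$, it contains a natural classical subgroup $L$ of large dimension, over an extension of $F$.

Over $\bar F$, the nontrivial composition factors of $V|_L$ are the conjugates of the natural module of $L$ under $\operatorname{Gal}(\bar F/F)$. If $L$ acts on a pair of totally singular subspaces, their duals with respect to the form occur as well. By Steinberg's classification of irreducible modules, twisting by $\alpha_M$ changes this set of modules. But $\alpha_M$ centralizes $L\le M^\infty$. This proves the claim.

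The $\alpha_M$ centralize $H^\infty$. So the group they generate contains no nontrivial linear element, and it embeds in $\operatorname{Aut}F\times\mathbb Z_2$. Distinct coatoms give distinct subgroups $\langle\alpha_M\rangle$, and at most three of these have order $2$.

Choose a triangle whose orders are odd. They are then three distinct primes $r_1,r_2,r_3$. The group $C_T(\alpha_1\alpha_2)^\infty$ lies in $M_1\cap M_2$, hence in $M_3^\infty$. It is a subfield subgroup on which $\alpha_3$ induces a field automorphism of order $r_3$, a contradiction.

### 5.9. The class (g)

We use the following results, all for classical groups of large dimension.

- **(S1)** A group in $\mathcal S$ has order at most $\max(q^{3d},(d+2)!)$, and less than $q^{3d}$ if its socle is not alternating [Li].
- **(S2)** Let $L$ have natural module of dimension $d_1$ over a field with $q_1$ elements. In cross characteristic, its nontrivial projective representations have degree at least $q_1^{d_1/3}$ [LS]. In defining characteristic, its nontrivial irreducible modules have dimension at least $d_1^2/3$, apart from the twists of the natural module and its dual [Li].
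- **(S3)** In defining characteristic, an absolutely irreducible module has a unique decomposition into indecomposable tensor factors. Each factor is a twist of a restricted module, and every tensor decomposition is a grouping of these factors. This follows from Steinberg's theorems and [S, (1.6)].
- **(S4)** Let $\mathbf X<\mathbf Y$ be simple classical algebraic groups with natural modules $W_{\mathbf X}$ and $W_{\mathbf Y}$. Suppose $\mathbf X$ is irreducible on $W_{\mathbf Y}$, and also on a nontrivial restricted, tensor indecomposable $\mathbf Y$-module other than $W_{\mathbf Y}$ and its dual. Then $\dim W_{\mathbf Y}\le(\dim W_{\mathbf X})^2$.

Statement (S4) is read from Seitz's classification [S, Theorem 1 and Table 1]. In unbounded rank, $W_{\mathbf Y}$ restricts to the natural module of $\mathbf X$, or to its exterior or symmetric square. The family added in [CT] is reducible on $W_{\mathbf Y}$.

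Subspace stabilizers have order at least $q^{d^2/12}$. By (S1), they lie in no coatom of $(G,H_0)$. So $H_0$ is irreducible, and $|H_0|\ge d$.

*Step 1: the socle of a proper member $K\in\mathcal S$ is classical, of large dimension and of characteristic $p$.* By $(\ast)$, only the characteristic is in question. Let $d_1,q_1$ be the parameters of the socle.

The group $K$ is the top of a large almost simple model, and only class (g) is left. So there are subgroups $K>K'>K''\ge H_0$, each of class (g) in the previous one, with classical socles of large dimension. Let $d_2,q_2$ be the parameters of $K'$. By (S1), and since $|K'|\ge q_2^{d_2^2/3}$,
$$d\le|K''|\le q_2^{3d_2}\le|K'|^{9/d_2}\le q_1^{27d_1/d_2}.$$
By (S2), this rules out cross characteristic.

*Step 2: every proper member belongs to $\mathcal S$.* Otherwise let $Y$ be a maximal geometric member. It is not a coatom, so it is maximal in a proper member $Y'\in\mathcal S$. By Step 1 and (S2), the natural module of $Y'$ has dimension $d'=O(\sqrt d)$. By (S1), $|Y|<q^{3d}$.

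Together with $(\ast)$, this bound on the order excludes the stabilizers of subspaces, direct decompositions, extension fields and forms. It also excludes tensor products of two factors of which one has dimension less than $10$. A subfield subgroup has no representation of dimension $d'$. A normalizer of symplectic type would be of the same type in $Y'$, by Aschbacher's theorem, which would give $d'=d$.

So $V$ is the tensor product of the natural modules of the components $Y_1,Y_2,\dots$ of $Y$. There are at least two of them, of dimension at least $10$. Since $d'\ne d$, Aschbacher's theorem shows that they act on distinct direct summands of the natural module of $Y'$.

Choose long root elements $a,b\in Y_1$ supported on orthogonal nondegenerate subspaces (on distinct direct summands in the linear case). By Witt's theorem, the pair $(a,b)$ is conjugate in the socle of $Y'$ to a pair $(a,b')$ with $b'\in Y_2$. But on $V$ we have $(a-1)(b-1)=0$ and $(a-1)(b'-1)\ne0$, a contradiction.

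*Step 3: the socles of the coatoms are tensor indecomposable on $\bar V=V\otimes\bar F$.* For a proper member $K$, let $e(K)$ be the number of tensor factors given by (S3). The Frobenius map defining $T$ permutes these factors. It does so transitively, since otherwise the stabilizer of the grouping by orbits would be a member with several components, against Step 2.

So for each divisor $e$ of $e(K)$, there is a unique Frobenius-stable grouping into $e$ parts. Its stabilizer $Y_e$ contains $K$. For $e>1$, the socle of $Y_e$ is a classical group whose twisted natural modules are these parts, so $e(Y_e)=e$.

If the claim fails, it fails for all coatoms, by homogeneity. Let $K$ be the intersection of a triangle. Then $M_i=Y_{e_i}$ for three distinct divisors $e_i$ of $e(K)$. From $M_i\cap M_j=K$ and $\langle M_i,M_j\rangle=G$ we get $\operatorname{lcm}(e_i,e_j)=e(K)$ and $\gcd(e_i,e_j)=1$. So $e_1e_2=e_1e_3$, a contradiction.

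*Step 4: conclusion.* Steps 1 to 3 hold in a large contraction of any large almost simple model. Choose a coatom $K_1$ which cuts off one vertex. Then $(K_1,H)$ is again a large almost simple model. Repeating this gives $G>K_1>K_2>K_3$, with natural modules $W_i$ of dimension $d_i$. By Step 2, the socle of $K_3$ is absolutely irreducible on $V$ and on $W_1$.

By [ST], these absolutely irreducible embeddings in defining characteristic extend to simple algebraic groups $\mathbf X_3<\mathbf X_2<\mathbf X_1$. By Step 3, $\bar V$ is a twist of a restricted, tensor indecomposable $\mathbf X_1$-module. So (S4) gives $d_1\le d_3^2$. But (S2) gives $d_1\ge d_2^2/3\ge d_3^4/27$. This contradiction proves Theorem 5. ∎

## 6. The lattice $NC(n)$ is not a subgroup interval

### 6.1. Statement

**Theorem 6.1.** *There is an integer $n_0$ such that, for $n\ge n_0$, $NC(n)$ is not isomorphic to an interval in the subgroup lattice of a finite group.*

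We show in three steps that every large model has diagonal type. By Theorem 5 and Lemma 4.3, we already know that every large model has a large contraction of diagonal type.

### 6.2. Large models are reduced

Suppose that $(G,H)$ is large and not reduced, with $H$ core-free. By Lemma 4.1, there are a side $e$ and a normal subgroup $N$ with $HN=K_e$ and $H\cap N=1$. The group $N$ has no proper nontrivial $H$-invariant subgroup, and it is not abelian.

The model $(G,K_e)$ has a large contraction of diagonal type. Contract $(G,H)$ to the same sides together with $e$, and factor out the core. We may thus assume that $(G,K_e)$ itself has diagonal type. By Lemma 4.1, the core of $K_e$ meets $H$ trivially, so it equals $N$. Let $M/N$ be the socle of $G/N$.

For $x\not\ge e$, set $P_x=K_x\cap M$. This group meets $N$ trivially, its image in $M/N$ is subdirect, and $K_x=HP_x$. Let $e_1,e_2,\dots$ be the other sides. Their join is $1$, so the $P_{e_i}$ generate $M$. No join of three of them lies above $e$. So for each $i$, Lemma 4.4 applies to $P=P_{e_i}$ and $P_j=P_{e_i\vee e_j}$. It writes $M$ as a product of commuting subgroups $Q_A$.

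Let $N'\le N$ be a minimal normal subgroup of $M$. If $Q_A$ does not centralize $N'$, it contains $N'$, and all the other $Q_{A'}$ centralize it. So at most one simple factor of $P_{e_i}$ acts nontrivially on $N'$. Since $P_0$ is subdirect in $P_{e_i}$, these two groups induce the same automorphisms of $N'$.

This holds for every $i$. So $M$ induces the same group as $P_0$, and this group is simple. Hence it is the group of inner automorphisms of $N'$.

It follows that $M=N\times C_M(N)$. The projection onto $N$ is $H$-equivariant and nontrivial on $P_0$. Since $H$ is transitive on the simple factors of $P_{e_1}$, the projection is injective on $P_{e_1}$. The image of $P_0<P_{e_1}$ is then a proper nontrivial $H$-invariant subgroup of $N$, a contradiction.

### 6.3. Large models have no product coatom

We use the notations of 4.2. Suppose that $c=c_{gh}$ is a product. By Theorem 5, the classes of Lemma 4.3 (2) have bounded size. On one of the two arcs between $g$ and $h$, choose many sides which are inequivalent to each other and to $g$. Take a proper contraction to these sides together with $g$ and $h$.

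Now $H\cap N\ne1$, the sides $g$ and $h$ are adjacent, and $c$ is the only product coatom. It cuts off a single vertex. Set $U=\pi(c)$. By Lemma 4.3 (1), $U$ is the only proper $H_1$-invariant subgroup of $T$ containing $\pi(0)$. In particular $\pi(0)=U$, and the atoms $g$ and $h$ are subdirect.

The subgroup $UC_T(U)$ is proper and invariant, so $C_T(U)=Z(U)$. The abelian normal subgroup $Z(U)^X$ of $K_c$ lies in $H$ by Lemma 4.1. So it lies in the proper subdirect subgroup $N_g$. Hence $C_T(U)=1$.

We have $N_g\cap U^X=H\cap N=N_h\cap U^X$. So $N_g$ and $N_h$ have the same blocks, namely the minimal supports of the nontrivial elements of $H\cap N$. They correspond to extensions $\psi_g,\psi_h$ of $\varphi$ with the same domain $S$. For $s\in S$, both $\psi_g(s)$ and $\psi_h(s)$ restrict on $U$ to the action of $s$ on one diagonal factor of $H\cap N$.

Since $\operatorname{Out}T$ is solvable, both automorphisms are inner for $s\in S^\infty$. Since $C_T(U)=1$, they are then equal. Finally $(S,H_1)$ is the dual model of $(G,K_g)$, so $S=H_1S^\infty$. Therefore $\psi_g=\psi_h$ and $g=h$, a contradiction.

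### 6.4. Large models have diagonal type

Suppose that a large model does not have diagonal type. By 6.2, 6.3 and Lemma 4.3 (1), $H\cap N=1$ and every $x\ne0$ is subdirect. So $T$ has no proper nontrivial $H_1$-invariant subgroup.

This forces $\varphi(H_1)\ge\operatorname{Inn}T$. Otherwise $\varphi(H_1)$ embeds in $\operatorname{Out}T$, so it has a nontrivial normal $r$-subgroup $A$. Then $C_T(A)=1$, so $r$ does not divide $|T|$. By coprime action, $A$ normalizes a unique Sylow subgroup of $T$ for each prime, and these would be $H_1$-invariant.

By 4.2 and self-duality, the extensions of $\varphi$ form a poset isomorphic to $NC(n)\setminus\{1\}$. Write $(S_B,\psi_B)$ for the extension indexed by $\langle B\rangle$. Choose three vertices, let $I$ be the set of all the others, and let $e$ be a side inside $I$. Write $(S,\psi)$ for the extension indexed by $e$.

Below, $B$ runs over the seven proper sets of vertices containing $I$. The three sets $I\cup\{j\}$ have join $1$, so **the $\psi_{I\cup\{j\}}$ have no common extension.** We shall construct one.

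Each $(S_B,H_1)$ is a large model. By 6.2 and 6.3, its contraction $(S_B,S)$ has diagonal type. Let $C_B$ be the core of $S$ in $S_B$, and let $P_B/C_B$ be the socle of $S_B/C_B$.

*All the cores are equal.* Clearly $C_B\le C_I$, and we work modulo $C_B$. The subdirect subgroup $S_I\cap P_B$ is a minimal normal subgroup of $S_I$ which is not contained in $S$. So $C_I$ centralizes it, and fixes each of its blocks. In the dual model of $(S_B,S)$, the group $C_I$ is thus a normal subgroup contained in a proper member of the interval. That model is reduced, so $C_I$ normalizes one simple factor of $P_B$, hence all of them. Since it centralizes a subdirect subgroup, it centralizes $P_B$. So $C_I=C_B$. We denote this group by $C$.

*Case $\psi(C)\ne1$.* Then $\psi(C)\ge\operatorname{Inn}T$. The subgroups $C\cap\psi^{-1}(\operatorname{Inn}T)$ and $C\cap\ker\psi$ are normal in every $S_B$, and $\psi_B$ is the action of $S_B$ on their quotient $T$. The group generated by the $S_B$ also acts on this quotient. This is a common extension.

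*Case $\psi(C)=1$.* We factor out $C$. The image of $\psi_B$ is almost simple, whereas $P_B$ has several simple factors. So $\psi_B$ is trivial on $P_B$.

The kernel of the action of $S_I$ on the simple factors of $P_I$ is solvable modulo $P_I$. Hence $\psi_I$ is trivial on this kernel. By Lemma 4.4, the group $P$ generated by the $P_{I\cup\{j\}}$ is a product of commuting subgroups $Q_A$. These are distinct, and $S$ permutes them as it permutes the factors $A$ of $P_I$.

Since $P$ normalizes each $Q_A$, the group $P\cap S$ normalizes each $A$. So $\psi(P\cap S)=1$, and $\psi$ extends to a homomorphism of $SP$ which is trivial on $P$. As $S_{I\cup\{j\}}=SP_{I\cup\{j\}}$, this is again a common extension.

Both cases give a contradiction.

### 6.5. Proof of Theorem 6.1

By 6.4, there is an $n_0$ such that every model of size $n\ge n_0$ has diagonal type. Suppose a model of such a size exists, and choose one with $|G|$ minimal. Its dual model has the same size and a smaller group, which is absurd. ∎

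Together with Theorem 3.1, this answers the question of the introduction.

**Corollary 6.5.** *Infinitely many lattices of intermediate subfactors of irreducible, finite depth inclusions of hyperfinite $\mathrm{II}_1$ factors are not intervals in the subgroup lattice of any finite group.*

### 6.6. Congruence lattices

**Corollary 6.6.** *For $n\geq\max(n_0,4)$, $NC(n)$ is not the congruence lattice of a finite algebra.*

*Proof.* We adapt the reduction of Pálfy and Pudlák [PP]. First, $NC(n)$ is a simple lattice. Indeed a nontrivial lattice congruence identifies some chord with $0$. It then does so for the adjacent chords, since $NC(3)$ is simple, and hence for all chords.

Let $\Omega$ be a smallest algebra with congruence lattice $NC(n)$. We may take its operations to be its unary polynomials. For an idempotent operation $f$, restriction to $f(\Omega)$ is a surjective homomorphism onto the congruence lattice of the induced algebra [PP, Lemma 1]. By simplicity and minimality, $f$ is the identity or a constant.

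So every sufficiently long product of non-bijective operations is constant. The images of an atom under these operations therefore generate a strictly smaller congruence, which is $0$. The atoms have join $1$, so all non-bijective operations are constant. Thus $\Omega$ is, in effect, a set with a group action.

Let $r$ be the number of orbits, and let $m$ be the partition into orbits. A complement $x$ of $m$ identifies all the orbits with a single one, whose congruence lattice has some height $\rho$. The intervals $[0,x]$ and $[m,1]$ have height $r-1$. The interval $[x,1]$ has height $\rho$, and $[0,m]$ has height $r\rho$. Since $NC(n)$ is graded, $\rho=0$ or $r=1$.

In the first case the lattice is a full partition lattice, which $NC(n)$ is not. In the second case it is a subgroup interval, against Theorem 6.1. ∎

### 6.7. Further directions

The lattice $NC(3)$ is the subgroup lattice of $\mathbb Z_2\times\mathbb Z_2$. We do not know the smallest $n$ for which $NC(n)$ is not an interval. Our inclusions have irrational index, so they do not come from Kac algebras. This leaves the following question in the setting of [DT].

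**Problem.** Is every interval in the lattice of coideal subalgebras of a finite dimensional Kac algebra isomorphic to an interval in the subgroup lattice of a finite group?
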